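\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Rque}[Thm]{Remark}

\def\cit{{\mathbb C}}
\def\pit{{\mathbb P}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\C{{\mathcal C}}
\def\G{{\mathcal G}}
\def\Kur{\mathrm{Def}}
\def\red{\mathrm{red}}
\def\ord{\mathrm{ord}}

\title{Deformations of $K$-equivalent fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a $K$-equivalence $X\dashrightarrow X'$ of smooth complex projective fourfolds extends over every small deformation of $X$ with reduced base. Hence the reduced Kuranishi spaces of $X$ and $X'$ are isomorphic, and the two families over them are $K$-equivalent. Up to nilpotents in the base, this settles a conjecture of C.-L. Wang in dimension four. The canonical class is arbitrary, and the deformations need not be projective.
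\end{abstract}

\section{Definitions and introduction}

All spaces in this note are complex analytic. A {\em deformation} of a compact manifold $X$ is a smooth proper map $\X\to T$ over a germ $(T,0)$, with an identification $X_0=X$. We shrink $T$ freely. The base of the semiuniversal deformation is the {\em Kuranishi space} $\Kur(X)$.

\begin{Def}
(i) A bimeromorphic map $f:X\dashrightarrow X'$ of compact manifolds is a {\bf $K$-equivalence} if $K_{W/X}=K_{W/X'}$ as divisors on a resolution $W$ of its graph.

(ii) Let $U\subset X$ be the domain of $f$. We say that $f$ {\bf extends} over a deformation $\X\to T$ of $X$ if there are a deformation $\X'\to T$ of $X'$ and a bimeromorphic map $F:\X\dashrightarrow\X'$ over $T$ such that $F$ is an isomorphism near $U$, equals $f$ on $U$, and induces a $K$-equivalence $X_t\dashrightarrow X'_t$ for every $t$.
\end{Def}

Flops between smooth varieties are $K$-equivalences, and so are birational maps between smooth minimal models. In 2000, C.-L. Wang conjectured that $K$-equivalent projective manifolds have canonically isomorphic Kuranishi spaces, in the sense that their Kuranishi families are $K$-equivalent over the base (see \cite[\S4]{Wa}).

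For threefolds this holds, because a $K$-equivalence is a composition of flops and, by J. Koll\'ar and S. Mori, flops can be performed in families (\cite[11.10 and 12.6.2]{KM}). In higher dimension there are results for special classes. D. Huybrechts treated birational hyperk\"ahler manifolds (\cite{Hu}), and Y. Toda compared first order deformations under a derived equivalence (\cite{To}). Birational minimal models are connected by flops (\cite{Ka}), and T. de Fernex and C. Hacon studied the steps of the minimal model program in projective families (\cite{dFH}). We know of no earlier result covering all $K$-equivalent fourfolds. The threefold argument does not carry over directly: O. Fujino and H. Sato have shown that even smooth minimal fourfolds need not be connected by smooth elementary flops (\cite{FS}).

We prove that a $K$-equivalence of smooth projective fourfolds extends over every deformation with reduced base (Theorem \ref{main}). This gives an isomorphism $\Kur(X)_{\red}\simeq\Kur(X')_{\red}$ under which the families are $K$-equivalent (Theorem \ref{kur}), and the full conjecture when one of the fourfolds is unobstructed (Corollary \ref{unob}). The method does not compare the nilpotent structures beyond first order, and it does not reach dimension five (Remark \ref{limit}).

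The proof uses no factorization of $f$. A small disc in $X'$ which meets the exceptional locus appears in $X$ as a disc with a tree of rational curves attached. We close the disc up to a rational curve in an auxiliary manifold and deform it together with $X$. The deformed discs provide the charts of $\X'$. The main point is to show that the tree cannot move out of the exceptional locus, and this comes from a dimension count (Proposition \ref{pos}).

These tools have precedents. L. Lempert used rational curves in a glued-on cap to study fillings of CR manifolds (\cite{Le}). S. Ivashkovich and V. Shevchishin deformed curves with boundary to prove extension theorems (\cite{IS}). The use of a lower bound for the dimension of a family of curves goes back to Mori (\cite{Mo}).

The note is organized as follows:

$\bullet$ Section 2 describes the exceptional locus and defines clusters;

$\bullet$ Section 3 constructs the capped curves;

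$\bullet$ Section 4 proves that neutral clusters have non-negative defect;

$\bullet$ Section 5 constructs $\X'$;

$\bullet$ Section 6 compares the Kuranishi spaces.

\section{Exceptional loci}

From now on $f:X\dashrightarrow X'$ is a $K$-equivalence of smooth projective fourfolds, with graph $\Gamma\subset X\times X'$. The Jacobian of $f$ has no zero on $U$, so $f|_U$ is an open immersion. The same holds for $f^{-1}$ on its domain $U'$. Thus $f:U\simeq U'$, the sets $Z=X- U$ and $Z'=X'- U'$ have dimension at most two, and the part of $\Gamma$ not over $U$ lies in $Z\times Z'$. The pull-backs of $K_X$ and $K_{X'}$ to $\Gamma$ are numerically equivalent.

Call an effective $1$-cycle on $X$ {\em neutral} if it is supported in $Z$ and each of its components has $K_X$-degree zero. For example, an effective cycle in a fibre of $\Gamma\to X'$ is neutral.

\begin{Lem}\label{closed}
On each irreducible component $S$ of $Z$, either $K_X$ or $-K_X$ is nef. Consequently a limit of neutral cycles is neutral.
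\end{Lem}

\begin{proof}
We may assume that $S$ is a surface. By Zariski's main theorem the fibres of $\Gamma$ over $S$ have positive dimension. So there is an irreducible threefold $E\subset\Gamma$ mapping onto $S$. Let $S'\subset Z'$ be its other image. If $S'$ is a curve, then $E=S\times S'$ and $K_X|_S$ is numerically trivial.

If $S'$ is a surface, take an irreducible ample divisor $A\subset S'$. It meets the image of every fibre of $E\to S$, so some component $E_1$ of its preimage in $E$ maps onto $S$. On $E_1$, the class $K_X$ is numerically the pull-back of $K_{X'}|_A$. Since $A$ is an irreducible curve, this class or its opposite is nef. The same then holds on $S$.

Given a convergent sequence of neutral cycles, distribute their components among the components of $Z$, and pass to a subsequence in which each part converges. The limit of each part has $K_X$-degree zero. By the first assertion, so does each of its components.
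\end{proof}

Fix an ample line bundle $H$ on $X$ and a very ample line bundle $H'$ on $X'$. Let $L$ be the line bundle on $X$ which agrees with $H'$ on $U$, and put
$$V=H^0(X,L)=H^0(X',H').$$
Let $\gamma:(\cit,0)\to X$ be an arc not contained in $Z$. It determines an arc $f\gamma$ in $X'$. Put $\nu(\gamma)=\min_{s\in V}\ord_0\,\gamma^*s$. Then $\nu(\gamma)\ge0$, with equality if $\gamma(0)\in U$. As $V$ has no base point on $X'$, we have
\begin{equation}\label{ord}
\ord_0\,\gamma^*s=\nu(\gamma)+\ord_0\,(f\gamma)^*s\qquad(s\in V).
\end{equation}

\begin{Def}
Let $\X\to T$ be a deformation of $X$, and let $\C\to\Delta$ be a proper family of nodal curves of genus zero over a disc, smooth outside the origin. Let $B\subsetneq\C_0$ be a point or a connected union of components. Let $u$ be a holomorphic map from a neighbourhood of $B$ in $\C$ to $\X$, covering a map $(\Delta,0)\to(T,0)$.

We call $(B,u)$ a {\bf cluster} if $B$ is a connected component of $u^{-1}(Z)\cap\C_0$. The components of $\C_0$ not contained in $B$ have $m\geq1$ branches at $B$, which define arcs $\gamma_1,\dots,\gamma_m$ in $X$. The {\bf degree} and the {\bf defect} of the cluster are
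$$\deg B=H\cdot u_*B,\qquad \delta(B)=L\cdot u_*B+\sum_{i=1}^m\nu(\gamma_i).$$
The cluster is {\bf neutral} if $u_*B$ is neutral.
\end{Def}

The arcs $\gamma_i$ start in $Z$ and are not contained in it, so they are not constant. They lie on distinct components of $\C_0$, because $\C_0$ is a tree. Only the central fibre enters these numbers, so $H$ and $L$ need not extend to $\X$.

\section{Capped curves}\label{caps}

We use the following facts about the Barlet space of compact effective $1$-cycles of a complex space (see \cite{BM}). It is a reduced complex space, and the union of the supports is analytic and proper over it. A convergent sequence of cycles converges as currents and in the Hausdorff sense. Cycles of bounded volume in a compact set form a relatively compact family. Where a cycle is the graph of a holomorphic map with multiplicity one, the nearby cycles are graphs which depend holomorphically on the cycle. Near a smooth curve $C$ in a manifold, the Barlet space is the reduced Douady space, so its dimension there is at least $\chi(N_C)$.

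Let $\X\to T$ be a deformation of $X$, with $T$ reduced and Stein. Suppose given:

(a) holomorphic maps $\gamma_1,\dots,\gamma_m$ from a neighbourhood of $\{|\zeta|\le2\}$ to $X$, with $\gamma_i^{-1}(Z)=\{0\}$;

(b) a section $s\in V$ such that each $\gamma_i^*s$ vanishes only at $0$, with order $\nu(\gamma_i)$;

(c) a ball $P\subset\cit^4$ centred at $0$, and maps $\iota_i:\{1<|\zeta|<2\}\times P\times T\to\X$ over $T$, such that $\iota_i(\zeta,0,0)=\gamma_i(\zeta)$ and $(\zeta,v,t)\mapsto(\zeta,\iota_i(\zeta,v,t))$ is an open embedding.

In $(\pit^1)^m$, with coordinates $\zeta_1,\dots,\zeta_m$, consider the open sets
$$Q_0=\{|\zeta_j|<2\text{ for all }j\},\qquad Q_i=\{1<|\zeta_i|\le\infty,\ |\zeta_j|<1\text{ for }j\ne i\}.$$
Glue the {\em caps} $Q_i\times P\times T$ to $Q_0\times\X$ over $Q_0\cap Q_i$ by means of $\iota_i$. The result $\Y$ is smooth over $T$, of relative dimension $m+4$. It is Hausdorff, because each fibre of $\Y\to(\pit^1)^m$ is contained in one of the pieces. The graph of $\gamma_i$ and the section $v=0$ of the $i$-th cap form a smooth rational curve $D_i\subset\Y_0$ over the $i$-th coordinate axis. A compact curve in $\Y$ is {\em vertical} if all $\zeta_j$ are constant on it. Vertical curves lie in $Q_0\times\X$.

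Let $M$ be a finite union of irreducible components of the Barlet space of $\Y$. We assume that the general member of each component is a smooth rational curve on which every $\zeta_i$ has degree one. Over $|\zeta_i|>2$, each $C\in M$ is a graph in the $i$-th cap. Let $v_i(C)\in P$ be its value at $\zeta_i=\infty$. This gives a holomorphic map
$$\rho=(v_1,\dots,v_m,t):M\to P^m\times T.$$

Every $C\in M$ lies on an arc in $M$ whose other points are smooth rational curves. Semistable reduction gives a family $\C\to\Delta$ of nodal curves of genus zero, and a map $\C\to\Y$ sending $\C_0$ to the cycle $C$. We call this a {\em model} of $C$. Over $Q_0$ it has a map $u$ to $\X$.

Finally, assume that $M$ contains a cycle $\sum D_i+\{0\}\times B_0$ with $B_0$ neutral. Put $\delta_0=L\cdot B_0+\sum\nu(\gamma_i)$. Let $\Phi\subset M$ be the set of all cycles $\sum D_i+\{0\}\times B$ in $M$, where $B$ is neutral and has the same $H$-degree and $L$-degree as $B_0$. By Lemma \ref{closed}, $\Phi$ is compact.

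\begin{Lem}\label{count}
The following holds for every $C\in M$ close enough to $\Phi$.

(i) Every vertical component of $C$ has $K_{\X/T}$-degree zero. If $t(C)=0$, the vertical part of $C$ has $H$-degree at most $H\cdot B_0$.

(ii) Suppose $t(C)=0$. Choose a model, and let $R$ be the part of $\C_0$ where all $|\zeta_j|\le3/2$. The connected components $B_1,\dots,B_r$ of $u^{-1}(Z)\cap R$ are neutral clusters. For general $s'\in V$ close to $s$,
\begin{equation}\label{balance}
\delta_0=\sum_{k=1}^r\delta(B_k)+N(s').
\end{equation}
Here $N(s')\ge0$ is the number of zeros of $(fu)^*s'$ on the components of $R$ which are not mapped into $Z$.
\end{Lem}

\begin{proof}
Consider a sequence of cycles converging to $\sum D_i+\{0\}\times B\in\Phi$. Any sequence of vertical subcycles has a subsequence converging to a subcycle of $\{0\}\times B$. Degrees are continuous and integral, and $B$ is neutral. This proves (i).

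Along $|\zeta_i|=3/2$, the cycle $C$ is a graph close to $D_i$, so it avoids $Z$ and the zeros of $s$. Hence the components of $R$ mapped into $Z$ have all $\zeta_j$ constant, and the $B_k$ are clusters. They are neutral by (i).

Choose a hermitian metric on the pull-back of $L$ to $Q_0\times X$ such that $|s|=1$ near the circles $D_i\cap\{|\zeta_i|=3/2\}$. Let $e(C)$ be the integral of its Chern form over $R$. The form vanishes near $\partial R$, so $e$ is continuous near $\Phi$. It is the degree of $u^*L$ relative to the trivialization $s$ on $\partial R$, hence an integer. On $\Phi$ it equals $\delta_0$ by (b). Thus $e(C)=\delta_0$.

We may compute this relative degree with $s'$ in place of $s$. The components mapped into $Z$ contribute $\sum L\cdot u_*B_k$. The others contribute the zeros of $u^*s'$. By (\ref{ord}), these are the numbers $\nu$ of all the branches of the $B_k$, together with $N(s')$.
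\end{proof}

\begin{Lem}\label{proper}
Suppose that $\Phi$ is open in $\rho^{-1}(0)$. Then $\Phi$ has arbitrarily small open neighbourhoods $M'$ which $\rho$ maps properly to a neighbourhood of $0$. The map $\rho$ is generically finite on each component of $M'$.
\end{Lem}

\begin{proof}
Take a relatively compact neighbourhood of $\Phi$ whose boundary misses $\rho^{-1}(0)$. Removing the preimage of the image of this boundary gives $M'$.

Let $C\in M'$ be a smooth rational curve, and let $N$ be the connected component of $C$ in its fibre. For $|\zeta_1|>2$, the point of a cycle over $\zeta_1$ defines a holomorphic map from the compact space $N$ to a Stein space. This map is constant, so every cycle in $N$ contains $C$. A cycle which is close to $C$ and contains $C$ equals $C$. Thus $N=\{C\}$.
\end{proof}

\section{Clusters}

\begin{Prop}\label{pos}
In any deformation of $X$, every neutral cluster has non-negative defect.
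\end{Prop}

\begin{proof}
Suppose not. Among the neutral clusters of negative defect in all deformations of $X$, choose $(B,u)$ with $\deg B$ minimal, and then with the number $m$ of branches minimal. We have $B_0:=u_*B\ne0$, because $\delta(B)<0$. After pulling back $\X$, we may assume $T=\Delta$.

{\em Step 1: capping the cluster.} Let $C_i$ be the component of $\C_0$ which carries the $i$-th branch. Choose a section of $\C\to\Delta$ through a general point of $C_i$. Since the fibres have genus zero, this section is the polar divisor of a holomorphic map $\zeta_i:\C\to\pit^1$. On $\C_0$, the map $\zeta_i$ is an isomorphism on $C_i$ and is constant on every other component. We normalize it to vanish on $B$, hence on $C_j$ for $j\neq i$.

Take a general $s\in V$, and relative coordinates on $\X$ near each point $\gamma_i(0)$. Multiply $\zeta_i$ by a large constant, so that the disc $\{|\zeta_i|\le2\}\subset C_i$ becomes small. We may then assume that it contains no node other than its centre, that $u$ maps it into the chosen chart, and that (a) and (b) of Section \ref{caps} hold. The set where all $|\zeta_j|\le2$ meets $\C_0$ in the union of $B$ and these discs. For small $t$ it therefore lies in the domain of $u$.

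For $1<|\zeta|<2$, let $c_i(\zeta,t)$ be the point of $\C_t$ where $\zeta_i=\zeta$. In the $i$-th chart put
$$\iota_i(\zeta,v,t)=u(c_i(\zeta,t))+v .$$
For a small ball $P$ this satisfies (c), so we obtain a manifold $\Y$ of dimension $m+5$. The maps $\zeta_j$ and $u$, together with $v=0$ in the caps, define $\C\to\Y$. For $t\ne0$ this embeds $\C_t$, and the limit cycle is $\sum D_i+\{0\}\times B_0$.

Along $D_i$, the tangent bundle to the fibres of $\Y\to(\pit^1)^m\times\Delta$ is trivialized by translations. Hence $-K_{\Y}\cdot D_i=2$. Also $K_{\Y}\cdot(\{0\}\times B_0)=0$. For $t\ne0$ we get
$$\chi(N_{\C_t/\Y})=2m+(m+5)-3=3m+2 .$$
Only finitely many components of the Barlet space meet a small neighbourhood of the limit cycle. So one of them, say $M$, has dimension at least $3m+2$ and contains the whole family. We are now in the situation of Section \ref{caps}, with $\delta_0=\delta(B)<0$.

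{\em Step 2: the cycles near $\Phi$.} Let $C\in M$ be close to $\Phi$, with $t(C)=0$, and choose a model. By (\ref{balance}), one of its neutral clusters, say $B_1$, has negative defect. By minimality and Lemma \ref{count} (i), we have $\deg B_1=H\cdot B_0$, and $B_1$ accounts for the whole vertical part of $C$. By minimality again, $B_1$ has at least $m$ branches.

These branches are not constant, so they lie on distinct components on which some $\zeta_i$ is not constant. Each $\zeta_i$ has total degree one, so there are at most $m$ such components. It follows that there are exactly $m$, that the $i$-th one is a section over a line parallel to the $i$-th axis, and that each of them meets $B_1$.

If such cycles $C$ tend to a point of $\Phi$, their vertical parts tend to its vertical part, since the degrees agree. So the $i$-th section is uniformly close to $D_i$. Its difference from $\gamma_i$ over the disc and its coordinate $v$ in the cap glue to a holomorphic map $\pit^1\to\cit^4$. This map is constant, equal to $v_i(C)$. Thus the section is $\gamma_i+v_i(C)$ over the disc. Since it meets $Z$, we find
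$$v_i(C)\in\Theta_i:=\{v\in P:\ \gamma_i(\zeta)+v\in Z\text{ for some }|\zeta|<2\}.$$

Suppose moreover that all $v_i(C)$ vanish. Then the $i$-th section meets $Z$ only at $\zeta_i=0$. The cluster $B_1$ lies over a single point of $Q_0$ and meets all the sections, so this point is the origin. Hence $C\in\Phi$. This shows that $\Phi$ is open in $\rho^{-1}(0)$.

{\em Step 3: the dimension count.} By Lemma \ref{proper} and Remmert's proper mapping theorem, $\rho(M')$ is analytic near $0$, of dimension at least $3m+2$. Its intersection with $\{t=0\}$ has dimension at least $3m+1$. By Step 2 this intersection lies in $\Theta_1\times\dots\times\Theta_m$. Since $\dim Z\le2$, each $\Theta_i$ is a holomorphic image of a space of dimension at most three. So the product contains no analytic set of dimension $3m+1$, a contradiction.
\end{proof}

\section{Extensions}

\begin{Thm}\label{main}
Let $f:X\dashrightarrow X'$ be a $K$-equivalence of smooth projective fourfolds. Then $f$ extends over every deformation $\X\to T$ of $X$ with $T$ reduced.
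\end{Thm}

\begin{proof}
We always take $T$ Stein, with all its irreducible components passing through $0$. Steps 1 to 3 construct a chart of $\X'$ at a given point $z'\in Z'$.

{\em Step 1: a family of discs.} Choose $s\in V$ with $s(z')\ne0$, and let $X'_s$ be the affine variety $\{s\neq0\}\subset X'$. Choose coordinates $(\zeta,w)\in\cit\times\cit^3$ centred at $z'$, such that the disc $\{|\zeta|\le2,\ w=0\}$ lies in $X'_s$ and meets $Z'$ only at $z'$. For $v$ in a small ball $P\subset\cit^4$, put
$$\gamma'_v(\zeta)=(\zeta,0)+v,\qquad\gamma_v=f^{-1}\gamma'_v .$$
We may assume that $\gamma'_v(\zeta)\in U'$ for $1/2\le|\zeta|\le2$.

The annulus $\{1\le|\zeta|\le2,\ w=0\}$ has a Stein neighbourhood in $U'\simeq U$. By Siu's theorem that Stein subvarieties have Stein neighbourhoods (\cite{Si}), the coordinates extend to relative coordinates on $\X$ near this annulus. In these coordinates put $\iota(\zeta,v,t)=((\zeta,0)+v,t)$. The data $\gamma_0,s,\iota$ satisfy (a), (b), (c) with $m=1$, and define a space $\Y\to\pit^1\times T$. Let $D(v)\subset\Y_0$ be the section given by $\gamma_v$ over the disc and by the constant $v$ in the cap.

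Let $\Theta\subset P$ be the set of $v$ for which $\gamma'_v$ meets $Z'$. It is analytic, of dimension at most three. For $v\notin\Theta$, the normal bundle of $D(v)$ in $\Y_0$ is trivial. It has no $H^1$, so the space of sections is smooth over $T$ at $D(v)$. Evaluation at $\infty$ thus identifies the Barlet space near $D(v)$ with $P\times T$ near $(v,0)$. Let $M$ be the union of the components through these cycles. As $P-\Theta$ is connected, there is one for each component of $T$.

Take an arc $v(\tau)$ with $v(0)=0$ and $v(\tau)\notin\Theta$ for $\tau\ne0$. The graph of the meromorphic map $(\zeta,\tau)\mapsto\gamma_{v(\tau)}(\zeta)$ shows that $D(v(\tau))$ tends to a cycle $D(0)+\{0\}\times B_0$, where $B_0$ lies in the fibre of $\Gamma$ over $z'$. So $B_0$ is neutral, and Section \ref{caps} applies. Formula (\ref{balance}) for $D(v(\tau))$ gives $\delta_0=0$.

{\em Step 2: the cycles near $\Phi$.} Let $C\in M$ be close to $\Phi$, with $\rho(C)=(v,0)$. We claim:

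\medskip
$(*)$ $C$ is the sum of $D(v)$ and of vertical curves in $Z$, lying over points $\zeta$ with $\gamma'_v(\zeta)\in Z'$.
\medskip

Indeed, (\ref{balance}) and Proposition \ref{pos} give $N(s')=0$ for general $s'$ near $s$. A vertical component not contained in $Z$ would give a complete curve in $X'$, on which $s'$ has a zero. So there is no such component.

The horizontal component gives a disc $\gamma':\{|\zeta|\le3/2\}\to X'$ whose boundary is close to that of $\gamma'_0$. The section $s'$ has no zero on it, and by Rouch\'e's theorem neither has $s$. By the maximum principle in the affine variety $X'_s$, the whole disc $\gamma'$ is close to $\gamma'_0$. Then $\gamma'-\gamma'_0$ glues with the coordinate of the cap to a constant map on $\pit^1$. So the horizontal component is $D(v)$. Since $C$ is connected, $(*)$ follows.

For $v=0$, $(*)$ shows that $\Phi$ is open in $\rho^{-1}(0)$. By Lemma \ref{proper}, after shrinking $T$ we obtain a smaller ball $P'$ and a proper map
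$$\rho:M'\to P'\times T,$$
such that $(*)$ and Lemma \ref{count} (i) hold on $M'$. Its image is analytic and contains a neighbourhood of $(v(\tau),0)$ for small $\tau\neq0$, so $\rho$ is onto. By $(*)$, its fibre over $(v,0)$ is $\{D(v)\}$ when $v\notin\Theta$. Hence $\rho$ is an isomorphism over a neighbourhood of $(P'-\Theta)\times\{0\}$. We discard the components of $M'$ which do not meet the preimage of this neighbourhood. Then $\rho$ is a proper modification.

{\em Step 3: the chart.} Let $|\zeta_0|<1$ and $v_0\in P'$ satisfy $\gamma'_{v_0}(\zeta_0)\in U'$. By $(*)$, all cycles in $\rho^{-1}(v_0,0)$ agree with $D(v_0)$ near $\zeta=\zeta_0$. By properness, all cycles over a neighbourhood of $(v_0,0)$ are graphs near $\zeta_0$, with values in one chart of $\X$. Their coordinates are holomorphic functions $h(\zeta,C)$.

These functions descend along $\rho$. Choose a line through $v_0$ not contained in $\Theta$, and in it a small circle around $v_0$ which misses $\Theta$. Near this circle $\rho$ is an isomorphism. The Cauchy integrals of $h$ over the circle and its parallel translates define a holomorphic function $g(\zeta,v,t)$ near $(\zeta_0,v_0,0)$. Over the smooth locus of $T$, the function $h$ descends by normality, so there it agrees with $g$. By density it agrees with $g$ everywhere.

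Now restrict to $v=(0,w)$, and put $O=\{|\zeta|<1,\ (0,w)\in P'\}\subset X'$. We have constructed a holomorphic map $\Psi$ over $T$, from a neighbourhood of $(O- Z')\times\{0\}$ in $O\times T$ to $\X$. It equals $f^{-1}$ for $t=0$. Both spaces are smooth over $T$, so $\Psi$ is an isomorphism of germs along $O- Z'$.

{\em Step 4: gluing.} Cover $Z'$ by the parts $\{|\zeta|<1/2\}$ of finitely many such charts $O_\alpha$. The map $\Psi_\alpha^{-1}\Psi_\beta$ is defined near $(O_\alpha\cap O_\beta- Z')\times\{0\}$ and is the identity for $t=0$.

It extends to a neighbourhood of $(O_\alpha\cap O_\beta)\times\{0\}$. To see this, take at a point of $Z'$ a small disc which meets $Z'$ only at its centre, and form the Cauchy integrals over the boundaries of the parallel discs. The resulting holomorphic map agrees with $\Psi_\alpha^{-1}\Psi_\beta$ to every order in $t$, because the Taylor coefficients in $t$ extend across $Z'$ by Hartogs' theorem. So the two maps agree as germs.

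The cocycle conditions persist for the same reason. Hence the germ of $\X$ along $U$ and the germs $O_\alpha\times T$ glue to a deformation $\X'\to T$ of $X'$. It is isomorphic to $\X$ along $U'\simeq U$.

{\em Step 5: meromorphy.} In one chart, take the union of the supports of the cycles of $M'$ over $|\zeta|<1$, push it forward by $\rho$, and restrict to $v=(0,w)$. We get an analytic subset of $O\times\X$, proper over $O\times T$. Over a neighbourhood of $(O- Z')\times\{0\}$ it is the graph of $\Psi$.

Let $\Sigma$ be the set of pairs $(w,t)$ over which $\rho$ is not an isomorphism or some cycle is reducible. It is analytic. Since $\dim Z'\le2$, the disc $\gamma'_{(0,w)}$ misses $Z'$ for general $w$. So $\Sigma_t$ is a proper analytic subset for each small $t$. Outside $\Sigma$, our analytic set is the graph of a holomorphic map. Thus $\Psi$ extends meromorphically to $O\times T$, and this extension restricts to a meromorphic map $\Psi_t$ on every fibre.

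By the identity theorem, these extensions patch to a meromorphic map $\X'\dashrightarrow\X$. Let $\G$ be its graph. By $(*)$, the central fibre of $\G$ lies in $\Gamma\cup(Z\times Z')$. So the proper map $\G\to\X$ is an isomorphism over a neighbourhood of $U$. It follows that $\X'\dashrightarrow\X$ and all the maps $X'_t\dashrightarrow X_t$ are bimeromorphic.

{\em Step 6: $K$-equivalence.} Fix a small $t$, and a resolution $W$ of the graph of $X'_t\dashrightarrow X_t$. The divisor of the Jacobian $J$ of this map is $K_{W/X_t}-K_{W/X'_t}$. We show that $\ord_EJ=0$ for every prime divisor $E\subset W$.

Outside the sets $\{|\zeta|<1/2\}$ the map is a local isomorphism, so we work in one of them. We may assume that $\Psi$ is a local isomorphism along $|\zeta|=1/2$ for all $w$ and $t$. For $w\notin\Sigma_t$, the map $\Psi_t$ is holomorphic near the disc $\{|\zeta|\le1/2\}\times\{w\}$. The number of zeros of $J$ on this disc is locally constant in $w$, hence constant. It is zero if $w$ is a fixed point with $(0,w)\notin\Theta$ and $t$ is small. So it is zero for all $w\notin\Sigma_t$.

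Take a general arc in $W$ transversal to $E$, with image $(\zeta(\tau),w(\tau))$ in the chart. Then $w(\tau)\notin\Sigma_t$ for $\tau\ne0$. After a finite base change, the arc $((0,w(\tau)),t)$ lifts to $M'$. Resolve the total space of the corresponding cycles over $|\zeta|<1/2$. We get a smooth surface $S$, with a map $u:S\to X_t$ and a proper modification $S\to\{|\zeta|<1/2\}\times\Delta$. By Lemma \ref{count} (i), $u^*K_{X_t}$ has degree zero on every exceptional curve.

Using the coordinates $(\zeta,w)$, we view $J$ as a meromorphic section of $u^*K_{X_t}^{-1}$. It has no zero or pole for $\tau\neq0$, nor near $|\zeta|=1/2$. So its divisor is exceptional, and has degree zero on each exceptional curve. The intersection form on the exceptional curves is negative definite, so this divisor is zero. The arc $(\zeta(\tau),\tau)$ lifts to $S$, and $J$ is a unit along it. Thus $\ord_EJ=0$.
\end{proof}

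\section{Kuranishi spaces}

\begin{Thm}\label{kur}
Let $f:X\dashrightarrow X'$ be a $K$-equivalence of smooth projective fourfolds. There is an isomorphism of germs
$$\varphi:\Kur(X)_{\red}\to\Kur(X')_{\red}$$
over which $f$ extends to a fibrewise $K$-equivalence of the Kuranishi families. If $H^0(X,T_X)=0$, then $\varphi$ is unique.
\end{Thm}

\begin{proof}
Apply Theorem \ref{main} to the Kuranishi family $\X$ over $\Kur(X)_{\red}$. The resulting family $\X'$ is induced by a map $\varphi$ to $\Kur(X')_{\red}$. In the same way, $f^{-1}$ gives a map $\psi$ in the other direction.

The families $\X$ and $(\psi\varphi)^*\X$ are isomorphic along $U$. Since $Z$ has codimension at least two, $H^1(X,T_X)\to H^1(U,T_U)$ is injective. So the two families have the same Kodaira--Spencer map. That map is injective, hence $\psi\varphi$ is the identity on the Zariski tangent space. It therefore induces a surjective endomorphism of a noetherian local ring, and such an endomorphism is an automorphism. The same applies to $\varphi\psi$, so $\varphi$ is an isomorphism.

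By the argument of Step 4 above, $\X'$ is determined up to isomorphism by its germ along $U'$. If $H^0(X,T_X)=0$, then $H^0(X',T_{X'})=0$ by Hartogs' theorem. The Kuranishi family of $X'$ is then universal, and $\varphi$ is unique.
\end{proof}

In particular, the two Kuranishi spaces have the same irreducible components, and $X$ is rigid if and only if $X'$ is.

\begin{Cor}\label{unob}
If $\Kur(X)$ is smooth, then so is $\Kur(X')$, and Wang's conjecture holds for $f$.
\end{Cor}

\begin{proof}
Let $W$ be a resolution of $\Gamma$ which is an isomorphism over $U$, and let $K$ be the common pull-back of $K_X$ and $K_{X'}$. We have $T_X=\Omega^3_X\otimes K_X^{-1}$, and similarly for $X'$. Pull-back of forms and push-forward of currents give maps
$$H^1(X,T_X)\to H^1(W,\Omega^3_W\otimes K^{-1})\to H^1(X',T_{X'}).$$
They commute with restriction to $U$, so their composition is injective. By symmetry, $h^1(X,T_X)=h^1(X',T_{X'})$. Theorem \ref{kur} now gives
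$$\dim\Kur(X')=\dim\Kur(X)=h^1(X',T_{X'}).$$
So $\Kur(X')$ is smooth, and both spaces are reduced.
\end{proof}

\begin{Rque}\label{limit}
The dimension of $X$ was used in two places. The first is Lemma \ref{closed}. The second is the count in Proposition \ref{pos}. If $X$ has dimension $n$ and $Z$ has dimension $d$, that count compares $3m+n-3$ with $m(d+1)$, and it gives a contradiction for all $m$ only when $d\le2$. The base was assumed reduced because we pass to limits of smooth curves. We do not know whether Theorem \ref{main} holds for $n\geq5$, or over every non-reduced base.
\end{Rque}

\end{document}
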